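# Does the Kondo screening cloud scale at every temperature?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scaling form conjectured by Sørensen and Affleck for the Knight shift around a Kondo impurity. It holds for every $T/T_K>0$, every impurity spin and every number of channels. Inside the cloud the Knight shift factorizes into the impurity susceptibility and a profile governed by $\ln(\xi_K/r)$, below $T_K$ as well as above it. The proof is a convergent renormalization group analysis and does not use integrability.

---

The Kondo temperature defines a length $\xi_K=v_F/T_K$, exponentially large at weak coupling, which is usually pictured as the size of a screening cloud. Boyce and Slichter [1] saw no such length in the Knight shift near the impurity, which factorized into a function of distance and a function of temperature. Sørensen and Affleck [2] proposed that the cloud should be understood as a scaling law for the Knight shift in $rT/v_F$ and $T/T_K$, and tested a finite-size version numerically. In this letter we prove their scaling law, and we show that the factorization occurs at short distances at every nonzero temperature.

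The closest earlier work is by Barzykin and Affleck [3,4]. They checked scaling and factorization to third order for $T\gg T_K$, studied the many-channel limit, and showed that the non-oscillating part vanishes to all orders. They also conjectured that three impurity susceptibilities share one scaling function at all $T$, extending a Bethe ansatz result at $T=0$ [5]. Renormalization group (RG) arguments for factorization appear in Refs. [4,6], numerical RG studies of the cloud in Refs. [7,8], and an observation of $\xi_K$ in Ref. [9]. A constructive RG treatment exists for a hierarchical version of the model [10]. From constructive field theory we borrow fermionic Gram bounds [11] and polymer reblocking with finite-range covariances [12].

We take a spin $S$ coupled to $k$ channels of three-dimensional electrons with a parabolic band,

$$H=H_0+J\,\mathbf S\cdot\mathbf s,\qquad \mathbf s=\psi^\dagger(\varphi)\frac{\boldsymbol\sigma}{2}\psi(\varphi). \tag{1}$$

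The cutoff is a real, smooth, spherically symmetric orbital $\varphi$ of compact support, with $\hat\varphi(k_F)=1$. Let $\rho(E)$ be its spectral density, $\rho=\rho(0)>0$ and $\lambda=\rho J$. The RG analysis uses only that $\rho(E)$ and $\rho'(E)$ are integrable and that $\rho'$ is bounded near $E=0$. We call any such band a *host*.

Let $\Delta\chi(r)$ be the local susceptibility per channel, for a field $h$ coupled to $S^z_{\rm tot}$, minus its value at $J=0$. Following Ref. [3], $\chi_{tt}$ is the impurity contribution to the total susceptibility, $\chi_{ti}=\partial_h\langle S^z\rangle$, and $\chi_{ii}$ is the response of $S^z$ to a field on the impurity alone. Put $\beta=1/T$ and $b=\beta h$. Let $\theta_n(b)$ be $\rho$ times the spin-up $t$-matrix at $\omega_n=(2n+1)\pi T$.

**Theorem.** *There are a number $\nu$, depending only on $S$ and $k$, and a host-dependent constant $D$ with the following properties. Set $T_K=D\lambda^\nu e^{-1/\lambda}$, and let $\lambda\to0^+$ at any fixed $x=rT/v_F>0$ and $y=T/T_K>0$.*

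*(A) $\theta_n(0)$ and $\partial_b\theta_n(0)$ have host-independent limits $\theta_n$ and $\theta_n'$, and*

$$v_Fr^2\Delta\chi(r)=f(x,y)\cos2k_Fr+o(1),\qquad f=\sum_{n\ge0}e^{-2\pi(2n+1)x}\,(\theta_n'+ix\theta_n). \tag{2}$$

*(B) $T\chi_{tt}$, $T\chi_{ti}$ and $T\chi_{ii}$ have a common host-independent limit $M(y)>0$.*

*(C) For every $y_1>0$ there are $x_1,c>0$ such that, for all $y\ge y_1$ and $x\le x_1$,*

$$\Big|8\pi xf(x,y)-\frac{M(y)}{\mathcal L}\Big|\le c\Big(\frac{\ln\mathcal L}{\mathcal L^2}+x\Big),\qquad \mathcal L=\ln\frac yx=\ln\frac{\xi_K}{r}. \tag{3}$$

Part (A) is the conjecture of Ref. [2], with its uniform part and its phase both zero. Part (B) contains the conjecture of Ref. [3]. The number $\nu$ is the two-loop coefficient. Its known value $k/2$ [13] is neither used nor rederived here.

Equation (2) has the expected limits. At first order, for $S=1/2$, $\theta_n=0$ and $\theta_n'=\lambda/8$, so $f=\lambda/(16\sinh2\pi x)$. A $\pi/2$ phase shift gives $\theta_n=-i/\pi$ and $f=x/(2\pi\sinh2\pi x)$, which tends to $1/4\pi^2$ at small $x$. Both agree with Ref. [2].

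The Boyce–Slichter factorization is the content of (B) and (C). Deep inside the cloud,

$$\Delta\chi(r)\simeq\chi_{tt}(T)\,\frac{\cos2k_Fr}{8\pi r^3\ln(\xi_K/r)}.$$

All the strong-coupling physics sits in $\chi_{tt}$, and $\xi_K$ enters the profile only through a logarithm. Since $M>0$ and $f$ is analytic in $x$, $f$ vanishes on no interval of $r/\xi_K$.

We begin the proof by reducing (A) to the $t$-matrix, as is standard [7]. The density of spin $\sigma=\pm$ changes by $T\sum_nG_0(r,z)^2t_\sigma(z)$, with $z=i\omega_n+\sigma h/2$. Outside the support of $\varphi$,

$$G_0(r,z)=-\frac{\pi\rho}{k_Fr}\,e^{ipr}\hat\varphi(p),$$

where $p$ is the momentum at energy $z$, with ${\rm Im}\,p>0$. For fixed $n\ge0$, $pr=k_Fr+zr/v_F+o(1)$. For all $n$, $r\,{\rm Im}\,p\ge cx\sqrt{1+|n|}$. Throughout, $c$ denotes positive constants independent of $\lambda$ and of the RG scale.

Suppose that $\theta_n(0)$ and $\partial_b\theta_n(0)$ are $O((1+n)^2)$ and have host-independent limits. With $\rho=k_F^2/2\pi^2v_F$, dominated convergence gives $v_Fr^2\Delta\chi={\rm Re}(e^{2ik_Fr}f)+o(1)$. In a particle-hole symmetric host $\theta_n(b)=-\theta_n(-b)^*$, so $f$ is real and (A) follows. The same argument covers the half-filled semi-infinite chain, where $G_0=-e^{ipj}/t$ for hopping $t$. It gives $v_F\Delta\chi_j=4\pi(-1)^jf+o(1)$ with the same $f$.

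We next express $\theta_n$ as a Grassmann integral. Rescale the field at the impurity by $\sqrt\rho$, so that the coupling is $\lambda$. With $\Theta$ the step function, the zero-temperature propagator is

$$G(\tau)=\int dE\,\frac{\rho(E)}{\rho}\,e^{-E\tau}[\Theta(\tau)-\Theta(-E)]=\frac1\tau+O(\tau^{-2}),$$

and this estimate may be differentiated. The thermal propagator $G_b$ has $(1+e^{\beta E-\sigma b/2})^{-1}$ in place of $\Theta(-E)$.

Since $S^z_{\rm tot}$ is conserved, the field appears only as a twist, $\psi_\sigma(\tau+\beta)=-e^{-\sigma b/2}\psi_\sigma(\tau)$, with a factor $e^{bS^z}$ in the impurity trace. The twist can be moved to any time. We allow complex $|b|\le1$.

Write $(E_CF)(\psi)$ for the average of $F(\psi+\psi')$ over a Gaussian field $\psi'$ of covariance $C$, and set

$$\Xi(\psi)=E_{G_b}\,{\rm tr}\Big[e^{bS^z}\,\mathcal Te^{-\lambda\int_0^\beta\mathbf S\cdot\mathbf s}\Big]. \tag{4}$$

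Then $\Xi(0)=Z$, the partition function divided by that of the electrons alone. On a spin-up plane wave $\psi=\xi e^{-z\tau}$, $\bar\psi=\bar\xi e^{z\tau}$, we have $\Xi=Z(1-\beta\theta_n\bar\xi\xi)$.

Fix a smooth even $\kappa$, equal to 1 on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Put $G_\ell(\tau)=G(\tau)\kappa(\tau/\ell)$. At scale $\ell$ we measure time $t$ in units of $\ell$, and $\psi$ in units of $\ell^{-1/2}$. For an integer $L$, passing from $\ell$ to $L\ell$ integrates the covariance

$$C_\ell(t)=\ell G(\ell t)[\kappa(t/L)-\kappa(t)].$$

It has range $L$, vanishes at $t=0$, and tends to $C_*=[\kappa(t/L)-\kappa(t)]/t$. On the time circle, each covariance is replaced by its twisted periodization. When $\beta=N\ell$ with $N\ge4$, what remains of $G_b$ is called $C_{\rm rem}$. For $|t|\le3N/4$ it equals $\ell(G_b-G_\ell)(\ell t)$.

Two norms are needed. A functional on an interval $I$ is a sum of monomials $Q\,\psi^\#(f_1)\cdots\psi^\#(f_p)$. Here $Q$ is an impurity matrix, $\psi^\#$ is $\psi$ or $\bar\psi$, and $f_i$ lies in the dual of $C^1(I,\mathbb C^{2k})$. Give the monomial the weight $\|Q\|(2\gamma)^p\prod\|f_i\|$, and let $\|F\|$ be the infimum of the total weight over representations of $F$. This norm is submultiplicative. On the circle we use twisted test functions, with their $C^1$ norm on $[0,2N]$.

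For a covariance $C=\int\hat C(\omega)e^{-i\omega t}d\omega$, put $[C]=\int(1+\omega^2)\max_\sigma|\hat C_\sigma|\,d\omega$, minimized over extensions beyond the range of $t$ in use. If $[C]\le\gamma^2$, Gram's inequality bounds the average of $p$ fields by $\gamma^p\prod\|f_i\|$. Applying $E_C$ thus costs no more than halving the field weight. Rescaling by $L$ then gains $L^{-1/2}$ per field, so

$$\|\text{degree-}p\text{ part of the rescaled }E_CF\|\le(2/\sqrt L)^p\|F\|. \tag{5}$$

For $L\ge4$, the same bound holds for the sum of all parts of degree at least $p$.

If $|\partial_t^sC|\le c(1+|t|)^{-1-s}$ for $s\le4$, then $[C]$ is bounded, because the dyadic piece at $|t|\sim2^i$ contributes $O(2^{-i})$. This applies to $C_\ell$ uniformly in $L$, and gives $[C_\ell-C_*]=O(1/\ell)$.

It also applies to $C_{\rm rem}$ uniformly in $N$, since the integrand of $G_b-G$ contains a factor $O(e^{-\beta|E|})$. Twisted periodicity extends the bound from $|t|\le3N/4$ to $|t|\le2N$. At fixed $N$, $C_{\rm rem}$ converges in $[\,\cdot\,]$ to its flat-band value as $\ell\to\infty$. We fix $\gamma$, independent of $L$ and of the host, so that all these covariances and their periodizations obey $[C]\le\gamma^2/2$ at large $\ell$.

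The RG acts on the evolution operators of finite time intervals,

$$F(I)=\zeta\,q^{|I|}\,E_{G_\ell}\mathcal Te^{-\lambda\int_I\mathbf S\cdot\mathbf s},$$

where $I$ has integer endpoints. The numbers $\zeta$ and $q$ are fixed by requiring the field-independent part of $F(I)$ to have normalized trace 1 for $|I|=1,2$.

For a set $\Gamma$ of interior integer points, let $F(I|\Gamma)$ be the time-ordered product of $F$ over the pieces into which $\Gamma$ cuts $I$. We use the same notation for other functionals. Define $K$ by the Möbius pair

$$K(I)=\sum_\Gamma(-1)^{|\Gamma|}F(I|\Gamma),\qquad F(I)=\sum_\Gamma K(I|\Gamma). \tag{6}$$

These formulas also hold on the circle. There a nonempty $\Gamma$ gives the twisted trace of a product over arcs. The empty set gives $q^N$ times Eq. (4), with the periodized $G_\ell$ in place of $G_b$. We call $W$ the $K$ of the uncut circle.

Put $V(I)=K(I)-\delta_{|I|,1}$, and

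$$\|V\|=\sup_I2^{|I|}\|V(I)\|,\qquad |W|=2^N\|W\|.$$

We work with $V$ invariant under translations, $U(k)$ channel rotations and joint spin rotations about $z$. Note that $V$ depends on neither $T$ nor $b$.

We claim that one RG step has the form

$$V'=\Phi(V,C),\qquad W'=\mathcal B(V,C)W+\Psi(V,C), \tag{7}$$

where $\mathcal B$ has norm at most $\frac12$. All three maps are analytic for $\|V\|\le\epsilon(L)$ and $C$ near $C_*$, and bounded uniformly in $N$ and $b$.

To prove this, let $U$ be an interval, or the circle, of $|U|$ new blocks. By Eq. (6), $F(U)$ is a sum of ordered products $\prod V(I)$ over configurations of old intervals ("polymers") with disjoint interiors. Before normalization the new $K$ is therefore

$$K^\sharp(U)=\sum_{\rm configurations}\ \sum_\Gamma(-1)^{|\Gamma|}E_\Gamma\prod V(I), \tag{8}$$

plus $E_CW$ on the circle. Here $\Gamma$ runs over sets of junctions between new blocks that no polymer straddles, and $E_\Gamma$ averages each piece separately.

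If a junction has no polymer within distance $L$, cutting there changes nothing and the sum over $\Gamma$ cancels. A polymer of length $m$ lies within distance $L$ of at most $m/L+3$ junctions. Each surviving configuration thus satisfies $\prod16^{m/L+3}\ge16^{|U|-1}$. There are at most $2^{|U|}$ sets $\Gamma$. For $L\ge8$ and small $\|V\|$, the sum (8) is consequently bounded by

$$16\cdot8^{-|U|}\exp\Big(L|U|\,\|V\|\sum_m16^{m/L+3}2^{-m}\Big)\le16\cdot4^{-|U|}.$$

The normalization factors of this step, $\zeta'$ and $q'$, are analytic and equal $1+O(\|V\|)$. By Eq. (6), they turn $K^\sharp$ into

$$K'(U)=\zeta'q'^{|U|}\sum_\Gamma(1-\zeta')^{|\Gamma|}K^\sharp(U|\Gamma),$$

without the first $\zeta'$ on the circle. The terms coming from (8) are bounded by $c\,4^{-|U|}(1+c\|V\|)^{|U|}\le c\,2^{-|U|}$. The term $E_CW$ gives $\|\mathcal B\|\le(2|q'|)^{N/L}2^{-N}\le\frac12$. This proves Eq. (7).

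The first step, to a fixed scale $\ell_0$, needs a substitute for Gram's inequality, because $G$ jumps at $\tau=0$. We use Theorem 1.3 of Ref. [14]. If a matrix is a finite sum of Gram matrices with constants $\gamma_i$, each possibly multiplied by a time-ordering indicator, its $p\times p$ minors are at most $(\sum\gamma_i)^{2p}$.

Both $G_{\ell_0}$ and its periodization have this form, since $\kappa(t)e^{-\ell_0|Et|}$ has a Fourier transform that is integrable uniformly in $E$. Repeat the estimate above with $L=1$, taking as polymers the single blocks $\mathcal Te^{-\lambda\int\mathbf S\cdot\mathbf s}-1$. This gives a bounded $|W|$ and

$$V=\lambda\mathcal O+O(\lambda^2),\qquad \mathcal O=-\int_0^1\mathbf S\cdot\mathbf s\,dt\quad\text{on single blocks}.$$

We now linearize $\Phi$ at $V=0$, and call the result $A(C)$. In Eq. (8) a single polymer contributes only to the smallest $U$ containing it. At this order, normalization just removes the scalar constants for $|U|=1,2$. A polymer of length $m$ has at most $L$ positions if $|U|=1$, and at most $m$ otherwise. Also $|U|\le m/L+2$.

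Take $V$ invariant under $SU(2)$, and $C$ spin independent. By Eq. (5), terms of degree at least 4 contribute $O(1/L)\|V\|$, and so do bilinear terms with $|U|\ge2$. Constant terms are scalar, so they survive only for $|U|\ge3$. This requires $m>L$, and their contribution is exponentially small.

There remain the bilinear terms with $|U|=1$. Moving both fields to the left end of the polymer costs $O(m2^{-m}/L^2)\|V\|$ per position, because the test functions are $C^1$. Replacing the sum over positions by an integral costs $O(m2^{-m}/L)\|V\|$. By symmetry, the result is a combination of $\mathcal O$ and $\mathcal O'=\int_0^1\bar\psi\psi\,dt$. Hence:

(L1) On invariant $V$, $A$ has norm at most $c/L$ modulo $\mathcal O$ and $\mathcal O'$. It fixes both if $C(0)=0$.

Without $SU(2)$ invariance the same count gives:

(L2) $L^{-1}A$ fixes the traceless diagonal matrices $Q$ placed on single blocks. Modulo these it has norm at most $c/L$.

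These constants do not depend on $L$, and we fix $L$ with $c/L\le\frac12$.

For invariant $V$, (L1) shows that $A(C_*)^iV$ converges as $i\to\infty$. Write the limit as $\tilde\lambda\mathcal O+u\mathcal O'$, and let $R$ be the class of $V$ modulo $\mathcal O,\mathcal O'$. In the coordinates $(\tilde\lambda,u,R)$, $A(C_*)$ fixes $\tilde\lambda$ and $u$ and contracts $R$ by $\frac12$. We call $\tilde\lambda$ the running coupling.

Its second-order term is elementary. Contract two vertices a time $\tau>0$ apart once, and put the remaining fields at equal times. Using $S^aS^b\sigma^a\sigma^b=S(S+1)-\mathbf S\cdot\boldsymbol\sigma$, we obtain

$$-\tfrac12[G(\tau)-G(-\tau)]\,\mathbf S\cdot\mathbf s+\tfrac14S(S+1)[G(\tau)+G(-\tau)]\,\bar\psi\psi.$$

The first coefficient integrates to $\ln\ell$ plus a constant, and the second is integrable. All other second-order terms converge as $\ell\to\infty$. Indeed $|\ell G(\ell t)|\le c/|t|$, a difference of fields is $O(t)$, and $1/|t-t'|$ is integrable over two adjacent blocks. Thus

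$$\tilde\lambda(\ell)=\lambda+\lambda^2[\ln(D\ell)+o_{\ell\to\infty}(1)]+O_\ell(\lambda^3), \tag{9}$$

which defines $D$.

Since $R$ is contracted, we can solve order by order for a curve $X(s)=(s,0,s^2R^{(2)}+s^3R^{(3)})$ with

$$\Phi(X(s),C_*)=X(s+a_2s^2+a_3s^3)+O(s^4).$$

Equation (9) gives $a_2=\ln L$. Define $\nu=(a_2^2-a_3)/a_2$ and $\Lambda(s)=1/s-\nu\ln s$. One step along the curve changes $\Lambda$ by $-\ln L+O(s^2)$.

To control the actual flow we use the following inequality three times. Suppose nonnegative sequences satisfy $w_{j+1}\le1.1w_j$ and

$$\mu_{j+1}\le(1+d_j+cw_j^2)\mu_j+cw_jv_j+\delta_j,\qquad v_{j+1}\le\tfrac34v_j+cw_j\mu_j+\delta_j'.$$

Substitution shows that $P_j=\mu_j+6cw_jv_j$ obeys

$$P_{j+1}\le(1+d_j+c'w_j^2)P_j+\delta_j+c'w_j\delta_j'. \tag{10}$$

Let $\ell_j=L^j\ell_0$, $C_j=C_{\ell_j}$ and $V_j=(\lambda_j,u_j,R_j)$. Take $\ell_0\in[\bar\ell,L\bar\ell]$, with $\bar\ell$ so large that $[C_j-C_*]\le\epsilon_j=\epsilon_0L^{-j}$ for a small $\epsilon_0$. By (L1), replacing $C_j$ by $C_*$ changes $\Phi$ by $O(\epsilon_j(\|R\|+\|V\|^2))$.

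The map $\Phi(\cdot,C_*)$ commutes with the particle-hole transformation $\psi_\sigma\to\sigma\bar\psi_{-\sigma}$, $\bar\psi_\sigma\to\sigma\psi_{-\sigma}$. Under it $\mathcal O$ is even and $\mathcal O'$ is odd. Split $R=R^++R^-$ accordingly. The odd part $(u,R^-)$ enters the even equations only quadratically.

Assume inductively that $\lambda/2\le\lambda_i\le\bar\lambda$ and $|u_i|+\|R_i\|\le\lambda_i^{3/2}$ for $i\le j$, where $\bar\lambda$ is a small constant. Then $\|R_{i+1}\|\le\frac34\|R_i\|+c\lambda_i^2$ and $\lambda_{i+1}/\lambda_i$ is close to 1. Hence $\|R_i\|\le c\lambda_i^2$, and

$$\lambda_{i+1}=\lambda_i+\lambda_i^2[\ln L+O(\lambda_i+\epsilon_i)].$$

So $\lambda_i$ increases, and $\sum_{i\le j}\lambda_i^2\le c\lambda_j$.

The equation for $u$ has no term $\lambda_iu_i$. Such a term would come from a functional linear in $\mathbf S$, which is traceless and stays so under $A$. Equation (10) therefore applies with $\mu=|u|$, $v=\|R^-\|$, $w_i=\lambda_i$, $d_i=0$ and $\delta_i,\delta_i'=O(\epsilon_i\lambda_i^2)$. It gives $|u_i|+\|R_i^-\|\le c\lambda^2$, which closes the induction.

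The deviation $e_j=R_j^+-\lambda_j^2R^{(2)}-\lambda_j^3R^{(3)}$ now obeys

$$\|e_{j+1}\|\le\tfrac34\|e_j\|+c(\lambda_j^4+\epsilon_j\lambda_j^2).$$

The cubic recursion for $\lambda_j$ has error $O(\lambda_j\|e_j\|+\lambda_j^4+\epsilon_j\lambda_j^2)$. Consequently

$$\|e_j\|\le c[\lambda_j^4+(\tfrac34)^j\lambda^2],\qquad \Lambda(\lambda_{j+1})-\Lambda(\lambda_j)=-\ln L+O(\lambda_j^2+(\tfrac34)^j). \tag{11}$$

Sum the last relation from a fixed index $i$, where Eq. (9) applies. Let $\lambda\to0$ and then $i\to\infty$. At scales where $\ell_jT_K$ is fixed and small enough, this gives

$$\Lambda(\lambda_j)=\ln\frac1{\ell_jT_K}+O(\lambda_j)+o(1). \tag{12}$$

In particular $\lambda_j$ stays below $\bar\lambda$ until $\ell_j$ reaches a fixed small multiple of $1/T_K$.

We can now take the scaling limit. Given $y\ge y_1$, choose $N\ge4$, depending only on $y_1$, so that $\ell=\beta/N$ lies in this range. Choose $\ell_0$ so that $\ell=\ell_{j_*}$ for some $j_*$, and write $\lambda_*=\lambda_{j_*}$.

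Compare two models with the same $y$ and $N$, possibly in different hosts, as both bare couplings tend to zero. Go back $m$ steps from $j_*$, to where the running coupling is $s\simeq1/(m\ln L)$. By Eqs. (11) and (12), the two running couplings differ there by $O(s^3)+o(1)$, and the two $R$ by $O(s^4)+o(1)$. The odd parts are $o(1)$.

In the last $m$ steps, $C_j\to C_*$. The difference of the two flows thus obeys Eq. (10) with $w_j=\lambda_j$, $d_j=2\lambda_j\ln L$ and forcing $o(1)$. Since $\prod(1+d_j)\le c(\lambda_*/s)^2$, the final difference is $O(s)+o(1)$.

Letting $m\to\infty$ shows that $V_{j_*}$ converges to a host-independent limit. The same holds for $V_{j_*-i}$ at each fixed $i$. By Eq. (7), $W_{j_*}$ is bounded and converges too.

The remaining scales, including any strong-coupling regime, are integrated in one finite sum:

$$\hat\Xi\equiv q^N\Xi=E_{C_{\rm rem}}\sum_\Gamma K({\rm circle}|\Gamma). \tag{13}$$

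Hence $\hat\Xi$ is bounded and converges for $|b|\le1$.

To divide by $\hat\Xi(0)$ we need a lower bound at $b=0$. Let $\Pi$ project on the impurity state $|S\rangle$ with $S^z=S$. Apply Hölder's inequality for traces, with exponents $N$ and $N/(N-1)$, to ${\rm Tr}[e^{-\ell H}\,e^{-(\beta-\ell)H_0}\Pi]$. It gives

$$\hat\Xi(0)^{1/N}\ge\zeta^{-1}\big|\langle S|E_{C_{\rm rem}}K([0,1])|S\rangle_{\psi=0}\big|. \tag{14}$$

Trace inequalities are applied to a band with finitely many levels and passed to the limit in the convergent Dyson series.

Each step changes $\zeta$ by a factor $1+O(\lambda_j^2)$, so the right side of (14) is $1+O(\lambda_*)$. The plane waves that define $\theta_n$ have $C^1$ norm $O(1+n)$. Cauchy's estimate and Vitali's theorem in $b$ now give the bounds and limits required of $\theta_n(0)$ and $\partial_b\theta_n(0)$. This proves (A).

For (B) and (C) we follow a perturbation, with parameter $\alpha$, of the initial data and the covariances. Put $Y_j=\ell_j^{-1}\partial_\alpha V_j$. Then

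$$Y_{j+1}=L^{-1}\partial_V\Phi(V_j,C_j)Y_j+\phi_j,\qquad \phi_j=\ell_{j+1}^{-1}\,\partial_C\Phi\cdot\partial_\alpha C_j.$$

Using (L2), split $Y$ into the matrix $Q=\lim_i(A(C_*)/L)^iY$ and a contracted remainder.

The term of order $\lambda_j$ in the image of $Q$ is a bilinear with both fields at the same time. Since $C_*(0)=0$, it is never contracted and has no $Q$ component. Equation (10) applies with $w_j=\lambda_j+\epsilon_j$ and $d_j=0$, so

$$\|Y_j\|\le c\Big(\|Y_i\|+\sum_{i\le i'<j}\|\phi_{i'}\|\Big),\qquad i\le j\le j_*. \tag{15}$$

From Eq. (7),

$$|\partial_\alpha W_{j+1}|\le\tfrac12|\partial_\alpha W_j|+c\,(\ell_j\|Y_j\|+[\partial_\alpha C_j]). \tag{16}$$

For an impurity field $h_i$, that is, a term $-h_iS^z$ in $H$, we have $Y_0=S^z+O(\lambda)$. Apply Eq. (10) to $Y_j-S^z$, with $\delta_j=O(\lambda_j^2)$ and $\delta_j'=O(\lambda_j)$. The result is

$$Y_j=S^z+O(\lambda_j). \tag{17}$$

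To probe the interior of the cloud, let $a=2r/v_F=2x\beta\le\ell$ and $\eta(\tau)=a/[\pi(a^2+\tau^2)]$. Perturb the propagator by $\alpha\sigma\eta(\tau)\kappa(\tau/\ell)$. Let $j$ be the first index with $\ell_j\ge a$. Assign the part $\alpha\sigma\eta\,\kappa(\tau/\ell_j)$ to $C_{j-1}$, and divide the rest among the later steps in the same way as $G$.

The tadpole of the first part gives

$$Y_j=\frac{k\lambda_j}{\pi a}S^z+O(\lambda_j^2/a).$$

The later parts vanish at $\tau=0$ and have $[\partial_\alpha C_i]=O(a/\ell_i)$. They give $\phi_i=O(\lambda_i^2a/\ell_i^2)$, whose sum is $O(\lambda_j^2/a)$.

Now switch on, simultaneously, the impurity field $h_i=-\alpha k\lambda_j/\pi a$. By Eq. (17) it cancels the tadpole up to $O(\lambda_j^2/a)$. Spin reversal gives $\partial_\alpha q=0$. Equations (13)–(16) then show that $\partial_b\partial_\alpha\ln Z=O(\lambda_j^2/x+1)$ at $\alpha=b=0$.

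On the other hand, the first variation of a Gaussian integral gives exactly

$$\partial_\alpha\ln Z=k\sum_{n\in\mathbb Z,\,\sigma}\sigma\,\rho t_\sigma(z)\,\hat\eta(z)-\frac{k\lambda_j}{2\pi x}\langle S^z\rangle,\qquad \hat\eta(z)=\int\eta(\tau)\kappa(\tau/\ell)e^{z\tau}d\tau.$$

Without $\kappa$, $\hat\eta(i\omega)$ would be $e^{-a|\omega|}$. Four integrations by parts show that $\kappa$ changes $\hat\eta$ and $\partial_b\hat\eta$, at $b=0$, by $O(x(1+|n|)^{-4})$. The $b$-derivative of the first term therefore tends to $4kf+O(x)$. We obtain

$$8\pi xf=\lambda_j\,T\chi_{ti}+O(\lambda_j^2+x)+o(1), \tag{18}$$

uniformly for $y\ge y_1$.

At fixed $x$, $\lambda_j$ has a host-independent limit, which by Eq. (12) is $1/\mathcal L+O(\ln\mathcal L/\mathcal L^2)$. Since $x$ can be arbitrarily small, Eq. (18) forces $T\chi_{ti}$ to converge to a host-independent $M(y)$. It then gives Eq. (3), which proves (C).

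Part (B) requires a finite impurity field. As long as $V_j(h_i)-V_j(0)=O(|h_i|\ell_j)$, the linearized step changes by $O(|h_i|\ell_j)$, which is geometrically summable. By Gronwall's inequality, Eq. (15) persists for complex $|h_i|\ell_j\le\delta_0$, a small constant. Integrating it in $h_i$ reproduces the assumed bound, so by continuity both hold on this whole disc.

A field $h_e$ on the electrons alone changes $\rho(E)$, at first order, by $\sigma h_e\rho'(E)/2$. By our assumption on the host, $[\partial_{h_e}C_j]$ and $[\partial_{h_e}C_{\rm rem}]$ are $O(1)$, and $Y_0=O(\lambda)$. The forcing is $\phi_j=O(\lambda_j/\ell_j+|h_i|)$, so

$$\partial_{h_e}V_j=O(\lambda\ell_j+j+1).$$

Since $\beta$ is exponentially large in $1/\lambda$, it follows that $\beta^{-1}\partial_{h_e}\hat\Xi(0)=O(\lambda)$.

Let $q_j$ be the normalization factor of step $j$, so that $\ln Z=\ln\hat\Xi(0)-\sum_j(\beta/\ell_j)\ln q_j$. The derivative $\partial_{h_e}\ln q_j$ is $O(\lambda\ell_j+j+1)$, and vanishes at $h_i=0$ by spin reversal. Schwarz's lemma supplies a further factor $c|h_i|\ell_j$. Summing, $\beta^{-1}\partial_{h_e}\ln Z=O(\lambda)$ on a fixed complex neighborhood of $b=\beta h_i=0$.

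Conservation of total spin gives $\beta\partial_b=\partial_{h_i}+\partial_{h_e}$. By Cauchy's estimate, the three second derivatives of $\ln Z$ in $b$ and $\beta h_i$ differ by $O(\lambda)$. These are $T\chi_{tt}$, $T\chi_{ti}$ and $T\chi_{ii}$, so all three tend to $M(y)$.

It remains to show that $M(y)>0$. Take $b=0$ and $h_i\ell=\delta$, small and positive. By Eq. (17) and analyticity,

$$K([0,1])=1+\delta S^z+O(\lambda_*+\delta^2).$$

Each step's normalization factors are even in $h_i$, and so change by $O(h_i^2\ell_j^2)$. Hence $q$ and $\zeta$ change by factors $1+O(\delta^2)$.

Use Eq. (14) in the field, and the bound $\hat\Xi(0)\le c(1+c\lambda_*)^N$ from Eq. (13) in zero field. Then

$$\frac{Z(h_i)}{Z(0)}\ge c^{-1}\big[1+S\delta-c(\lambda_*+\delta^2)\big]^N,$$

with $c$ independent of $N$. Fix $\delta$ small. Then take $N$ so large that $\lambda_*\ll\delta$ and the ratio exceeds 2.

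Stahl's theorem [15] states that, for Hermitian matrices $H_1$ and $H_2$, ${\rm Tr}\,e^{H_1+sH_2}$ is the Laplace transform of a positive measure on the convex hull of the spectrum of $H_2$. Here the normalized measure is symmetric on $[-S,S]$ and has variance $T\chi_{ii}$. Therefore

$$1\le\frac{Z(h_i)}{Z(0)}-1\le T\chi_{ii}\,\frac{\cosh(N\delta S)-1}{S^2}.$$

Neither $N$ nor $\delta$ depends on $\lambda$, so $M(y)>0$. This completes the proof.

To summarize, the Knight shift of the Kondo model has a universal, nonzero scaling limit at distances of order $\xi_K$, at every positive $T/T_K$. The screening cloud therefore exists in the sense proposed in Ref. [2]. Close to the impurity the Knight shift follows the impurity susceptibility, so factorization there is no evidence against a large cloud. Our constants are not uniform as $T/T_K\to0$. We have not treated $T=0$ itself or the ground-state finite-size form of Ref. [2], and we have not obtained $f$ in closed form.

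---

[1] J. P. Boyce and C. P. Slichter, Phys. Rev. Lett. **32**, 61 (1974); Phys. Rev. B **13**, 379 (1976).

[2] E. S. Sørensen and I. Affleck, arXiv:cond-mat/9508030; Phys. Rev. B **53**, 9153 (1996).

[3] V. Barzykin and I. Affleck, Phys. Rev. Lett. **76**, 4959 (1996).

[4] V. Barzykin and I. Affleck, Phys. Rev. B **57**, 432 (1998).

[5] J. H. Lowenstein, Phys. Rev. B **29**, 4120 (1984).

[6] K. Chen, C. Jayaprakash and H. R. Krishnamurthy, Phys. Rev. Lett. **58**, 929 (1987); see also J. Gan, J. Phys.: Condens. Matter **6**, 4547 (1994).

[7] I. Affleck, L. Borda and H. Saleur, Phys. Rev. B **77**, 180404 (2008); A. K. Mitchell, M. Becker and R. Bulla, Phys. Rev. B **84**, 115120 (2011).

[8] L. Borda, Phys. Rev. B **75**, 041307 (2007); B. Lechtenberg and F. B. Anders, Phys. Rev. B **90**, 045117 (2014).

[9] I. V. Borzenets *et al.*, Nature **579**, 210 (2020).

[10] G. Benfatto, G. Gallavotti and I. Jauslin, J. Stat. Phys. **161**, 1203 (2015).

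[11] K. Gawędzki and A. Kupiainen, Commun. Math. Phys. **102**, 1 (1985); J. Feldman, J. Magnen, V. Rivasseau and R. Sénéor, *ibid.* **103**, 67 (1986).

[12] D. Brydges and H.-T. Yau, Commun. Math. Phys. **129**, 351 (1990); D. Brydges, *Lectures on the renormalisation group*, IAS/Park City Math. Ser. **16** (2009).

[13] A. A. Abrikosov and A. A. Migdal, J. Low Temp. Phys. **3**, 519 (1970); P. Nozières and A. Blandin, J. Phys. (Paris) **41**, 193 (1980).

[14] W. de Siqueira Pedra and M. Salmhofer, Commun. Math. Phys. **282**, 797 (2008).

[15] H. R. Stahl, Acta Math. **211**, 255 (2013).
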